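\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\Gcal}{\mathcal G}
\newcommand{\Rcal}{\mathcal R}
\newcommand{\Wcal}{\mathcal W}
\newcommand{\Dcal}{\mathcal D}
\newcommand{\Prob}{{\rm Prob}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Op}{O_\prec}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title[Gaussian fluctuations of the intermittent island]{Gaussian fluctuations of the intermittent island\\ in the planar parabolic Anderson model}
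\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}{\small{\bf Abstract.}
We study the parabolic Anderson model in the plane with a Poisson field of soft traps of intensity $\nu$. Its expected total mass at time $t$ is carried by an almost circular island with radius of order $t^{1/4}$. We determine how this island fluctuates. Under the annealed measure, and without any rescaling, the deviation of its boundary from a circle converges to a logarithmically correlated Gaussian field. The covariance is given explicitly by Bessel functions and does not depend on the shape of the traps. In any given direction, the position of the first trap and the outermost point of the Wiener sausage are asymptotically normal with variance $(\log t)/(8\pi\nu)$. The proof rests on area-preserving flows that bend the boundary without stretching it.}
\end{quote}

\section{Introduction and main results}

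\subsection{The parabolic Anderson model with Poissonian traps}
Let $\omega$ be a Poisson point process on $\R^2$ with intensity $\nu>0$. We write $\Prob$ for its law and $\langle\,\cdot\,\rangle$ for the expectation. Consider the solution of
\begin{equation}\label{PAM}
\partial_t v=\Delta v-Vv,\qquad v(0,\cdot)=\delta_0,\qquad\text{where }V(x)=\sum_{z\in\omega}W(x-z).
\end{equation}
Throughout we make the following assumption on the shape of a trap.

\medskip
{\bf Assumption (W).} {\it $W$ is nonnegative, radial, continuously differentiable and not identically zero, and it vanishes outside the unit disc.}
\medskip

Let $X$ be a Brownian motion with generator $\Delta$, started at $0$ under $\mathbb P_0$. The total mass is $U(t)=\int v(t,x)\,dx=\mathbb E_0\exp\{-\int_0^tV(X_s)\,ds\}$. The traps and paths responsible for its expectation are described by the \emph{annealed measure}
\[
\Q_t(d\omega,dX)=\frac1{\langle U(t)\rangle}\exp\Big\{-\int_0^tV(X_s)\,ds\Big\}\,\mathbb P_0(dX)\,\Prob(d\omega).
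\]

The model is \emph{intermittent}: the mass gathers on islands where the potential is exceptionally favourable. For i.i.d.\ potentials on the lattice, van der Hofstad, K\"onig and M\"orters \cite{HKM06} found four universality classes. Each comes with a length scale and a variational formula, whose minimiser predicts the shape of an island. Theorems confirming such predictions can be found in \cite{GKM07,GK09,BKS18}. The model \eqref{PAM} is the continuous representative of their class of potentials bounded from above, with $\gamma=0$ in their notation. Here the optimal island is a disc free of traps. Let $J_k$ be the Bessel functions and $j$ the first positive zero of $J_0$. The optimal radius minimises $tj^2R^{-2}+\pi\nu R^2$ over $R$, and so equals
\[
\alpha=\alpha(t)=\Big(\frac{j^2t}{\pi\nu}\Big)^{1/4}.
\]
This picture goes back to Donsker and Varadhan \cite{DV75}. Confinement of the path to the optimal ball was proved by Sznitman \cite{S91} for hard traps in the plane and by Povel \cite{P99} in higher dimensions; see also \cite{S98}. The corresponding results for random walk are due to Bolthausen \cite{B94}, Berestycki and Cerf \cite{BC18}, and Ding, Fukushima, Sun and Xu \cite{DFSX20}.

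These results are laws of large numbers. The sharpest of them place the boundary of the island in an annulus of width $\alpha^{c}$ for some $c<1$. The authors of \cite{DFSX20} ask for the true scale of the fluctuations. Ding and Xu \cite[Section~1.4]{DX20} list this as an open problem, and remark that even a prediction for the exponent in the plane is lacking. Both papers concern the lattice. Here we answer the question for the planar Brownian model. The exponent is zero, the scale is $\sqrt{\log t}$, and the fluctuation field has an explicit Gaussian limit.

\subsection{Main results}
We identify $\R^2$ with $\mathbb C$. Let $a_t$ be a point at which $v(t,\cdot)$ is maximal.

\subsubsection{The limiting field}
We take as the island the region where the solution is at least a small fraction $\eps_t$ of its maximum. Its radius in direction $\theta$, and the deviation of this radius from its mean, are
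\[
\rho_t(\theta)=\inf\big\{\rho>0\colon v(t,a_t+\rho e^{i\theta})\le\eps_t\,v(t,a_t)\big\},\qquad
h_t=\rho_t-\frac1{2\pi}\int_0^{2\pi}\rho_t(\theta)\,d\theta .
\]
Put $\gamma_k=1+jJ_k'(j)/J_k(j)$. For $k\ge2$ these numbers are positive, and $\gamma_k=k+O(1)$. With independent standard normal variables $\mathcal N_k,\mathcal N_k'$, define the random distribution
\begin{equation}\label{field}
h(\theta)=\sum_{k\ge2}\frac{\mathcal N_k\cos k\theta+\mathcal N_k'\sin k\theta}{\sqrt{2\pi\nu\gamma_k}} .
\end{equation}
Its covariance is $-(2\pi\nu)^{-1}\log|e^{i\theta}-e^{i\theta'}|$ plus a continuous function.

\begin{theorem}[Fluctuations of the island]\label{thm-field}
There is $C>0$ such that the following holds whenever $(\log t)^C/\alpha(t)\le\eps_t\le(\log t)^{-C}$. Under $\Q_t$, as $t\uparrow\infty$, $h_t$ converges in distribution to $h$ in the Sobolev space $H^{-\eta}$ of the circle, for every $\eta>0$.
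\end{theorem}

\subsubsection{The traps and the path}
The first trap and the outermost point of the Wiener sausage in direction $\theta$ are at the distances
\begin{align*}
\rho_t^{\rm trap}(\theta)&=\inf\{\rho>0\colon V(a_t+\rho e^{i\theta})>0\},\\
\rho_t^{\rm path}(\theta)&=\sup\{\rho\ge0\colon \dist(a_t+\rho e^{i\theta},X[0,t])\le1\}.
\end{align*}

\begin{theorem}[Fluctuations in given directions]\label{thm-point}
There is a random radius $R_t$, with $R_t/\alpha(t)\to1$ in probability, such that the following holds. Let $\theta_1,\dots,\theta_n$ be deterministic directions, which may depend on $t$, such that the limits
\[
\kappa_{kl}=\lim_{t\uparrow\infty}\frac{-\log\big(|e^{i\theta_k}-e^{i\theta_l}|+1/\alpha(t)\big)}{\log\alpha(t)}
\]
exist. Then, under $\Q_t$, the vector
\[
\sqrt{\frac{8\pi\nu}{\log t}}\;\big(\rho_t^{\rm trap}(\theta_k)-R_t\big)_{k=1,\dots,n}
\]
converges in distribution to a centred Gaussian vector with covariance matrix $(\kappa_{kl})$. Moreover, $|\rho_t^{\rm path}(\theta_k)-\rho_t^{\rm trap}(\theta_k)|\le(\log\log t)^C$ with probability tending to one, so the same limit holds for $\rho_t^{\rm path}$.
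\end{theorem}

\begin{remark}[Universality]
Neither limit depends on $W$. Since $\kappa_{kk}=1$, fixed distinct directions give independent standard normal variables. Two boundary points at distance $\alpha^{1-\kappa}$ have correlation $\kappa$, as for the Gaussian free field. \hfill$\Diamond$
\end{remark}

\begin{remark}[Scope]
We do not identify the fluctuations of $R_t$, and we do not treat hard traps, the quenched measure or higher dimensions. The proof uses smooth area-preserving maps in an essential way, so it does not apply on the lattice. \hfill$\Diamond$
\end{remark}

\subsection{Heuristic derivation}\label{sec-heur}
Displace the boundary of the optimal disc by $\re\sum_{k\ge2}h_ke^{ik\theta}$, keeping the area fixed. The cost of removing the traps does not change. By Rayleigh's formula \cite{PS51}, $t$ times the principal Dirichlet eigenvalue increases by about $\pi\nu\sum_k\gamma_k|h_k|^2$. Taking this as an energy gives \eqref{field}.

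The argument ignores the microscopic structure of the boundary. That structure has a free energy of order $\alpha$, whereas the effect we are after is of order one. We avoid computing it. In the plane, every normal displacement of a circle with mean zero extends to a divergence-free vector field whose strain vanishes on the circle. The flow of this field preserves the Poisson law, and near the boundary it is locally almost a rigid motion. Hence it carries the microscopic structure along at a negligible cost. We use such flows first to confine the boundary to a thin annulus, and then to identify the limit.

Several ingredients come from elsewhere. Proving a central limit theorem by transporting the points of a Gibbs measure is a method from log-gases and Coulomb gases \cite{J98,LS18}. Arguments that switch the trap configuration are central to \cite{DFSX20}. Lemmas~\ref{lem-reg} and~\ref{lem-flat} are modelled on the theory of the one-phase free boundary problem \cite{AC81,DS20}. Lemma~\ref{lem-start} follows the route via coarse graining and the Faber--Krahn inequality of \cite{S91,B94,P99,BC18}.

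\subsection{The constants $\gamma_k$}
Write $J_k(x)=(x/2)^kF_k(x)/k!$ with $F_k(x)=\sum_{n\geq0}(-x^2/4)^n/(n!\,(k+1)\cdots(k+n))$. For $k\ge1$, $F_k$ is positive on $[0,j]$. The function $F_k-1$ and its derivatives are $O(1/k)$ and have asymptotic expansions in powers of $1/k$. Hence $1/\gamma_k$ has such an expansion, starting with $1/k$, and for $x\in[j/2,j]$ and $q\in[0,1]$,
\begin{equation}\label{bessel}
\frac{J_k(qx)}{J_k(x)}=q^k\Big(1+O\Big(\frac{1-q}k\Big)\Big),\qquad 1+\frac{xJ_k'(x)}{J_k(x)}=\gamma_k+O(j-x).
\end{equation}
From $J_1=-J_0'$ we get $\gamma_1=0$, and Sturm's comparison theorem shows that $\gamma_k$ is strictly increasing in $k\ge1$.

We also need a maximum principle. Let $\Delta p+\lambda p=0$ in a disc $B$ of radius at most $j/\sqrt\lambda$, and let $p$ have mean zero on all concentric circles. Then
\begin{equation}\label{maxpr}
\sup_B|p|\le C\sup_{\partial B}|p| .
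\end{equation}
Indeed, subtract the harmonic extension of the boundary values, and use that $\lambda$ stays away from the Dirichlet eigenvalues with non-radial eigenfunctions.

In Section~\ref{sec-aux} we introduce a measure on trap configurations and collect estimates on the principal eigenfunction. Section~\ref{sec-bend} constructs the flows and confines the boundary. Section~\ref{sec-clt} contains the central limit theorem, and the two theorems are proved in Section~\ref{sec-proofs}.

\section{Auxiliary results on the principal eigenfunction}\label{sec-aux}

\subsection{The tilted ensemble}
Let $\T$ be the square torus of side $N=\lceil t^2\rceil$. Until Section~\ref{sec-proofs}, $\omega$ is a configuration on $\T$. Let $\lambda=\lambda(\omega)$ be the lowest eigenvalue of $-\Delta+V$, and let $u>0$ be the eigenfunction with $\int u^2=t$. We work under
\[
\bP(d\omega)=Z_t^{-1}e^{-t\lambda(\omega)}\,\Prob(d\omega),
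\]
with expectation $\bE$. Emptying a disc of radius $\alpha+1$ shows that $Z_t\ge\exp\{-2\pi\nu\alpha^2-C\alpha\}$. So, with probability at least $1-e^{-\alpha^2}$,
\begin{equation}\label{apriori}
\lambda\le C\alpha^{-2}\qquad\text{and}\qquad u\le e^{\lambda\alpha^2}e^{\alpha^2\Delta}u\le C\alpha .
\end{equation}

We use the estimates of this section in two settings.
\begin{itemize}
\item In the \emph{global setting}, $\Rcal=\T$ and $r=N$.
\item In the \emph{local setting}, $\Rcal=B(z_0,r)$ is a deterministic disc of radius $r=\exp\{(\log\log t)^2\}$, and we work on the event that $u\le Cr$ on $\Rcal$. All assertions then refer to a smaller concentric disc, say of radius $r/2$.
\end{itemize}
In both settings we work on the event \eqref{apriori}, take $t$ large, and put
\[
\ell=(\log r)^2 .
\]
We write $F\prec G$ or $F=\Op(G)$ if $|F|\le\ell^CG$. The letter $K$ denotes a large constant, on which the exponents hidden in $\prec$ do not depend. An event is \emph{exceptional} if its $\bP$-probability, conditionally on $\omega\setminus\Rcal$, is at most $e^{-c\ell}$. A union of $r^C$ exceptional events is exceptional.

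Let $\Ecal(\phi,\psi)=\int\nabla\phi\cdot\nabla\psi+(V-\lambda)\phi\psi$ and $\Ecal(\phi)=\Ecal(\phi,\phi)$. Then $\Ecal(u,\cdot)=0$ and $\Ecal(\chi u)=\int|\nabla\chi|^2u^2$ for Lipschitz $\chi$. If $\Ecal'$ is the form with the potential of another configuration $\omega'$ and the same number $\lambda$, then
\begin{equation}\label{test}
\lambda(\omega')-\lambda(\omega)\le\Ecal'(\phi)/\|\phi\|_2^2 .
\end{equation}
If a point of $\omega$ lies within distance $k\ge2$ of $x$, then Poincar\'e's inequality on dyadic discs around $x$ and around that point gives
\begin{equation}\label{hardy}
\int_{B(x,1)}\phi^2\le C(\log k)^2\int_{B(x,3k)}\big(|\nabla\phi|^2+V\phi^2\big).
\end{equation}

We modify configurations in two ways. First, let $\Phi$ be an area-preserving diffeomorphism that is the identity outside $\Rcal$. It preserves $\Prob$, so for $G\ge0$,
\begin{equation}\label{transport}
\bE\big[G(\Phi\omega)\,e^{-t(\lambda(\Phi\omega)-\lambda(\omega))}\big]=\bE[G(\omega)],
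\end{equation}
also conditionally on $\omega\setminus\Rcal$. In particular, the event $\{t(\lambda(\Phi\omega)-\lambda(\omega))\le-\ell\}$ is exceptional. The second way is resampling.

\begin{lemma}[Switching]\label{lem-switch}
Let $B_0\subset B\subset\Rcal$ and $\kappa\in\R$, and let $\mathcal A$ be an event depending on $\omega\cap B$. Let $E\subset\mathcal A$ consist of configurations $\omega$ such that $t\lambda(\omega')\le t\lambda(\omega)+\kappa$ for every $\omega'$ that agrees with $\omega$ outside $B$ and has no point in $B_0$. Then $\bP(E\mid\omega\setminus B)\le e^{\kappa+\nu|B_0|}\,\Prob(\mathcal A)$.
\end{lemma}

\begin{proof}
For $\omega\in E$, the partition function given $\omega\setminus B$ is at least $e^{-\nu|B_0|-t\lambda(\omega)-\kappa}$. So the conditional density of $\bP$ on $E$ is at most $e^{\kappa+\nu|B_0|}$.
\end{proof}

\subsection{Regularity}

\begin{lemma}\label{lem-reg}
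There is $c_0>0$ such that the following holds outside an exceptional event.
\begin{itemize}
\item[(i)] Every unit disc contains at most $\ell$ points of $\omega$, and $u\le\ell$ within distance $3$ of $\omega$.
\item[(ii)] $|\nabla u|\le\ell^3$.
\item[(iii)] If $\ell\le k\le\alpha$ and $u\le c_0k$ on $B(x,2k)$, then $B(x,k)$ meets $\omega$.
\item[(iv)] If $1\le m\le\alpha\ell^{-4}$ and $u\le m$ on $B(x,m\ell^4)$, then $u(x)+|\nabla u(x)|\le e^{-\ell}$.
\item[(v)] If $u\le e^{-\ell}$ within distance $3$ of a segment of length $\ell$, then $V>0$ somewhere on the segment.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Removing points lowers $\lambda$. So the first claim follows from Lemma~\ref{lem-switch} with $B_0=B$ a disc of radius $2$ around a lattice point and $\kappa=0$.

Next let $x$ be a lattice point within distance $1$ of some $z\in\omega$, and take $B_0=B=B(x,7)$. Let $\phi$ solve $\Delta\phi+\lambda\phi=0$ in $B(x,6)$ and equal $u$ outside. Then $\phi\ge u$ and $\|\phi\|_2^2\le2t$. By the inequalities of Poincar\'e and Harnack,
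\[
\Ecal'(\phi)\le-\int_{B(x,6)}\big(|\nabla(\phi-u)|^2-\lambda(\phi-u)^2+Vu^2\big)\le-c\int W(\cdot-z)\phi^2\le-c\sup_{B(x,4)}u^2 .
\]
If the supremum exceeds $\ell^2$, then \eqref{test} and Lemma~\ref{lem-switch} apply with $\kappa=-c\ell^2$.

(ii) Within distance $3$ of $\omega$ we have $u\le\ell$ and $|\Delta u|\le C\ell^2$. Hence $|\nabla u|\le C\ell^2$ within distance $5/2$. Otherwise let $k=\dist(x,\omega)-1$, so that $\Delta u+\lambda u=0$ in $B(x,k)$. If $k\ge c\min(\alpha,r)$, the interior gradient estimate gives $|\nabla u(x)|\le C$. If not, Harnack's inequality and comparison with $\log(k/|\cdot-x|)$ give $u\ge cu(x)/k$ on $B(x,k-1)$. This disc has a boundary point at distance $2$ from $\omega$. Hence $u(x)\le Ck\ell$ and $|\nabla u(x)|\le Cu(x)/k\le C\ell$.

(iii) Let $B\subset B(x,k)$ be a disc of radius $\lfloor k/2\rfloor$ around a lattice point, and $B_0=\emptyset$. Test with $\chi u$, where $\chi=0$ on $B(x,k)$, $\chi=1$ outside $B(x,2k)$ and $|\nabla\chi|\le1/k$. This gives $\kappa=Cc_0^2k^2$. The probability that $B$ is empty is at most $e^{-ck^2}$, so the claim holds for small $c_0$.

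(iv) Put $k=m\ell$. By (iii), all discs of radius $k$ centred in $B(x,m\ell^4/2)$ meet $\omega$. Integrating \eqref{hardy} over the centre gives $\int\chi^2u^2\le Ck^2\ell\int(|\nabla\chi|^2+\lambda\chi^2)u^2$ for $\chi$ supported in $B(x,m\ell^4/3)$. The term with $\lambda$ can be absorbed. So the integral of $u^2$ over a disc around $x$ drops by a factor $C/\ell$ when the radius is reduced by $k\ell$. After $\lceil\ell\rceil$ such steps it is below $e^{-4\ell}$. Now use $\Delta u\ge-\lambda u$ and $|\Delta u|\le C\ell u$.

(v) Argue as in (iii), with $B$ a rectangle of size $c\times\ell/2$ along the middle of the segment, taken from a family of $r^C$ rectangles. Here $\kappa=1$, and $B$ is empty with probability $e^{-c\ell}$. As $W$ is radial, a point in $B$ makes $V$ positive somewhere on the segment if $c$ is small.
\end{proof}

\subsection{Comparison with barriers}
Above the microscopic scale, $u$ almost minimises the functional of Alt and Caffarelli.

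\begin{lemma}[Almost minimality]\label{lem-min}
Outside an exceptional event the following holds. Let $\ell^{10}\le k\le\alpha\ell^{-10}$, and suppose that $u\le Ck$ on $B(x,10k)$. Put $m=\ell^4k^{1/3}$ and $\bar u=(u-m)_+$. If $g\ge0$, $|\nabla g|\le\ell^3$, and $g=\bar u$ outside $B(x,k)$, then
\[
I(\bar u)\le I(g)+\Op(k^{4/3}+k^4\alpha^{-2}),\qquad\text{where }I(g)=\int_{B(x,k)}\big(|\nabla g|^2+\nu\one\{g>0\}\big).
\]
\end{lemma}

\begin{proof}
Take a square $B\supset B(x,k+1)$ with integer corners and side at most $3k$. Tile it by $O(k^{4/3})$ cells of side about $k^{1/3}$. Let $B_1$ be the union of the cells that meet $\{\bar u>0\}$. Let $B_0$ be the union of the cells within distance $1$ of $\{g>m\}$. By the gradient bounds, $u>\ell$ on $B_1$, so $B_1$ contains no point of $\omega$, and $B_0\subset\{g>0\}$.

Let $\phi=(g-m)_+$ within distance $1$ of $B$, let $\phi=u$ at distance more than $m+1$ from $B$, and interpolate linearly in between. Let $\omega'$ be as in Lemma~\ref{lem-switch}. Its traps with centre in $B$ do not touch $\{\phi>0\}$. Its other traps act only outside $B(x,k)$, where $\phi\le u$. In the interpolation zone, which has area $\Op(k^{4/3})$, we have $\nabla\phi\prec1$. Also $\|\phi\|_2^2=t+O(\ell^6k^4)$. Therefore \eqref{test} gives
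\begin{align*}
t\lambda(\omega')-t\lambda(\omega)&\le\int_B\big(|\nabla g|^2-|\nabla\bar u|^2\big)+\Op(k^{4/3}+k^4\alpha^{-2})\\
&\le I(g)-I(\bar u)+\nu|B_1|-\nu|B_0|+\Op(k^{4/3}+k^4\alpha^{-2}).
\end{align*}
So if the assertion fails, Lemma~\ref{lem-switch} applies with $\mathcal A=\{\omega\cap B_1=\emptyset\}$ and $\kappa=\nu|B_1|-\nu|B_0|-\ell k^{4/3}$. The resulting probability $e^{-\ell k^{4/3}}$ can be summed over the $e^{O(k^{4/3})}$ pairs $(B_0,B_1)$ and over $B$.
\end{proof}

The next lemma shows that a good approximation of $u$ at some depth extends up to the boundary. Here $\eps>0$ is fixed and $(x_1,y)$ are any Cartesian coordinates.

\begin{lemma}\label{lem-flat}
Suppose that the conclusions of Lemmas~\ref{lem-reg} and~\ref{lem-min} hold. Let $\ell^{10K}\le M\le\alpha^{1-\eps}$, $s=M\ell^K$, $L=M\ell^{2K}$, and $\beta>0$ with $|\beta^2-\nu|\le\alpha^{-\eps}$. Assume that
\[
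|u-\beta y_+|\le2M\ \text{ on }B(0,20L),\qquad |u-\beta y|\le M/10\ \text{ on }[-L,L]\times\{2s\}.
\]
Then $|u-\beta y_+|\le M/3$ on $\{0\}\times[-2s,2s]$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem-min} with $k=2L$, and note that $m\le M/100$. Let $Q=(-L,L)\times(-2s,2s)$ and $M'=M\ell^5$. In $Q$ we have $\bar u>0$ for $y\ge M'$ and, by Lemma~\ref{lem-reg}(iv), $\bar u=0$ for $y\le-M'$. Consider the harmonic functions
\[
\varphi=\beta y\pm\Big(\frac M5+M\ell^6\,\frac{x_1^2-y^2+4s^2}{L^2}\Big).
\]
They are increasing in $y$ on $Q$. In the part of $Q$ where $|y|\le M'$ they satisfy $|\nabla\varphi|^2-\nu\prec M^2/L^2+\alpha^{-\eps}$.

On $\partial Q$ we have $\varphi_+\ge\bar u$ for the upper sign, and $\varphi_+\le\bar u$ for the lower sign. Accordingly, let $g=\min(\bar u,\varphi_+)$ or $g=\max(\bar u,\varphi_+)$ in $Q$, and $g=\bar u$ outside $Q$. Put $e=|\bar u-g|$ and $E=\{e>0\}$. Let $E'$ be the set where exactly one of $\bar u$ and $g$ is positive. It lies in $\{|y|\le M'\}$. Since $\int\nabla\varphi\cdot\nabla e=0$, expanding the squares gives
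\[
I(\bar u)-I(g)=\int_{E\cap\{\bar u>0\}}|\nabla(\bar u-\varphi)|^2\pm\int_{E'}\big(\nu-|\nabla\varphi|^2\big).
\]
Hence the first integral on the right is
\[
\Op\big(L^{4/3}+L^4\alpha^{-2}+M^3/L+ML\alpha^{-\eps}\big)=\Op(M^3/L).
\]
As $\partial_y\varphi>0$, we have $-\partial_ye\le|\nabla(\bar u-\varphi)|\one_{E\cap\{\bar u>0\}}$ almost everywhere, for both signs.

Let $e^*=\max e$. The function $e$ vanishes on $\partial Q$ and is $2\ell^3$-Lipschitz. So it reaches $e^*/2$ on all vertical segments over an interval of length $ce^*\ell^{-3}$. By the Cauchy--Schwarz inequality, each of them contributes at least $(e^*)^2/(16s)$ to the integral. Thus $(e^*)^3\prec sM^3/L=M^3\ell^{-K}$, and $e^*\le M/100$ for large $K$. Finally, $|\varphi-\beta y|\le M/4$ on $\{0\}\times[-2s,2s]$.
\end{proof}

\subsection{A first approximation by a disc}
Let $a$ be a point at which $u$ is maximal, and put
\[
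R=j/\sqrt\lambda,\qquad u_0(x)=u(a)\,J_0(j|x-a|/R)\,\one_{B(a,R)}(x),\qquad w=u-u_0 .
\]
Let $\beta=u(a)jJ_1(j)/R$ be the slope of $u_0$ at the edge of the disc.

\begin{lemma}\label{lem-start}
There is $\eps>0$ such that in the global setting, outside an exceptional event,
\[
\|w\|_\infty\le\alpha^{1-\eps},\qquad|R-\alpha|\le\alpha^{1-\eps},\qquad|\beta^2-\nu|\le\alpha^{-\eps}.
\]
\end{lemma}

\begin{proof}
Tile $\T$ by cells of side about $\alpha^{1/3}$. Put $m=\ell^4\alpha^{1/3}$, $\bar u=(u-m)_+$ and $\Omega=\{u>m\}$. The union $B_1$ of the cells meeting $\Omega$ contains no point of $\omega$, and there are at most $N^{2n}$ unions of $n$ cells. By a union bound, $t\lambda+(\nu-\alpha^{-1/2})|B_1|\le-\log Z_t+\ell$ outside an exceptional event. Hence
\[
t\lambda+\nu|B_1|\le2\pi\nu\alpha^2+C\alpha^{3/2}.
\]
In particular, $\Omega$ may be regarded as a subset of the plane.

The set of points within distance $3m/c_0$ of $\Omega$ has area $\Op(\alpha^2)$. By Lemma~\ref{lem-reg}(iii) and \eqref{hardy}, the integral of $u^2$ over its complement is $\Op(m^2\alpha^2)$. So $\|u-\bar u\|_2\prec m\alpha$. The principal Dirichlet eigenvalue $\lambda_\Omega$ of $\Omega$ is therefore at most $(1+\alpha^{-1/2})\lambda$, and
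\[
t\lambda_\Omega+\nu|\Omega|\le2\pi\nu\alpha^2(1+C\alpha^{-1/2}).
\]
The quantitative Faber--Krahn inequality \cite{BDV15} states that $|\Omega|\lambda_\Omega\ge\pi j^2+c\,(|\Omega\triangle B|/|\Omega|)^2$ for some disc $B$ of area $|\Omega|$. Since $t\pi j^2/A+\nu A$ has its minimum $2\pi\nu\alpha^2$ at $A=\pi\alpha^2$, we obtain $R/\alpha=1+O(\alpha^{-1/4})$ and $|\Omega\triangle B(a_1,\alpha)|\le C\alpha^{7/4}$ for some $a_1$.

The gradient bound now gives $u\prec\alpha^{7/8}$ outside $B(a_1,\alpha)$. So $(u-\alpha^{9/10})_+$ belongs to $H^1_0(B(a_1,\alpha))$, and its Rayleigh quotient is minimal up to a factor $1+O(\alpha^{-1/10})$. Let $u_1$ be the principal Dirichlet eigenfunction of this disc with $\|u_1\|_2^2=t$. Its slope at the edge is $\sqrt\nu$. The spectral gap of the disc gives $\|u-u_1\|_2\le C\alpha^{2-1/20}$, and the gradient bound turns this into $\|u-u_1\|_\infty\le\alpha^{1-1/100}$. As $u_1$ has a nondegenerate maximum, the claims follow.
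\end{proof}

\section{Bending the island}\label{sec-bend}

Except in Section~\ref{sec-local} we now use the global setting, and we assume the conclusions of Lemmas~\ref{lem-reg}, \ref{lem-min} and~\ref{lem-start}.

Suppose that $\|w\|_\infty\le M$, where $\ell\le M\le\alpha^{1-\eps}$. Put $M'=M\ell^5$, and let $y=R-|x-a|$ denote the depth of a point $x$. By Lemma~\ref{lem-reg}, $V=0$ for $y\ge M'/2$, so that $\Delta w+\lambda w=0$ there, and
\begin{equation}\label{wbounds}
|\nabla^iw|\le CM/y^i\ \text{ for }y\ge M',\ i=1,2,\qquad\quad u+|\nabla u|\le e^{-\ell}\ \text{ for }y\le-M'.
\end{equation}
The region $y\le-M'$ therefore contributes a negligible amount to all integrals of $u$ below. We call $\{|y|\le M'\}$ the \emph{strip}. Since $w$ and $\nabla w$ vanish at $a$, the expansion of $w$ in the disc $B'=B(a,R')$, $R'=R-M'$, has no modes of order $0$ or $1$:
\begin{equation}\label{modes}
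w(a+qR'e^{i\theta})=\re\sum_{k\ge2}\frac{J_k(qjR'/R)}{J_k(jR'/R)}\,w_ke^{ik\theta},\qquad0\le q\le1 .
\end{equation}

\subsection{Bending fields}
Let $\Theta$ be a set of boundedly many points of the unit circle, and let $1\le s\le\alpha$. We call $f(\zeta)=\sum_{k\ge2}f_k\zeta^k$ \emph{admissible at scale $s$} if
\begin{equation}\label{adm}
f^{(i)}(\zeta)\prec\big(s/\alpha+\dist(\zeta,\Theta)\big)^{-i}\qquad\text{for }|\zeta|\le1,\ 0\le i\le4 .
\end{equation}
Put $F(\zeta)=\sum_kf_k\zeta^k/k$ and
\[
\Psi=\im\Big[F+\tfrac12(1-|\zeta|^2)(f-F)\Big].
\]
Differentiation gives
\begin{equation}\label{key}
\partial_\zeta^2\Psi=\tfrac1{4i}(1-|\zeta|^2)(3F''+\zeta F''').
\end{equation}
Extend $\Psi$ to a $C^4$ function supported in $B(0,2)$, by a reflection of sufficiently high order in the radial variable. The \emph{bending field} of the circle $\partial B(a_0,R_0)$, where $R_0\asymp\alpha$, is
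\[
b(x)=(\partial_2\Psi,-\partial_1\Psi)\big((x-a_0)/R_0\big).
\]
It is divergence-free, and its normal component on the circle is $\re f$. Its \emph{strain} $S=\frac12(\nabla b+\nabla b^T)$ has, up to constant factors, the real and imaginary parts of $\partial_\zeta^2\Psi$ as entries. By \eqref{key}, $S$ vanishes on the circle. With $D(x)=s+\dist(x,a_0+R_0\Theta)$ we therefore have
\begin{equation}\label{bbounds}
\nabla^ib\prec D^{-i}\quad(0\le i\le3),\qquad S\prec\dist\big(\cdot,\partial B(a_0,R_0)\big)\,D^{-2}.
\end{equation}
Changing $(a_0,R_0)$ by $\Op(M)\le s$ changes $b$ by $\Op(M/D)$ and $\nabla b$ by $\Op(M/D^2)$. The integral of $D^{-2}$ is $\Op(1)$ over the support of $b$ and $\Op(1/s)$ over any circle. The integral of $D^{-3}$ over the support is $\Op(1/s)$.

Let $\Phi_\tau$ be the flow of $b$, and put
\[
Y=Y(\omega)=2\int S\nabla u\cdot\nabla u,\qquad Y_*=-2\pi\beta\,\re\sum_{k\ge2}\gamma_k\overline{f_k}\,w_k .
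\]

\begin{lemma}\label{lem-first}
If $\|w\|_\infty\le M$, $|a-a_0|+|R-R_0|\le M$ and $s\ge M\ell^K$, then
\[
Y=Y_*+\Op(M^2/s),\qquad t\lambda(\Phi_1\omega)-t\lambda(\omega)\le-Y+\Op(1+M^2/s).
\]
\end{lemma}

\begin{proof}
Let $p$ solve $\Delta p+\lambda p=0$ in $B=B(a,\rho)$, where $\rho\le R$. The symmetric tensor $\nabla u_0\otimes\nabla p+\nabla p\otimes\nabla u_0-(\nabla u_0\cdot\nabla p-\lambda u_0p){\rm Id}$ is divergence-free. So for every divergence-free $b$,
\begin{equation}\label{green}
2\int_BS\nabla u_0\cdot\nabla p=\int_{\partial B}\big(\partial_nu_0\;b\cdot\nabla p+\lambda u_0p\;b\cdot n\big).
\end{equation}
This vanishes for $p=u_0$. If $b$ is the bending field of $\partial B$ itself, then its tangential strain is zero on $\partial B$. That is, the derivative of its tangential component along $\partial B$ is $-b\cdot n/\rho$. Integrating by parts,
\begin{equation}\label{robin}
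\int_{\partial B}b\cdot\nabla p=\int_0^{2\pi}\re f(e^{i\theta})\,(\rho\,\partial_np+p)\,d\theta .
\end{equation}

In the strip $S\prec M/D^2$, so the strip contributes $\Op(M^2/s)$ to $Y$. In $B'$ write $u=u_0+w$. The term quadratic in $u_0$ vanishes. The term quadratic in $w$ is $\Op(\int M^2y^{-1}D^{-2})=\Op(M^2/s)$, by \eqref{wbounds} and \eqref{bbounds}. The mixed term $4\int_{B'}S\nabla u_0\cdot\nabla w$ is $\Op(M)$. Replacing $b$ in it by the bending field of $\partial B'$ costs another $\Op(M^2/s)$. Now apply \eqref{green} and \eqref{robin} with $p=w$. On $\partial B'$ we have $\partial_nu_0=-\beta(1+\Op(M/\alpha))$ and $\lambda u_0\prec M/\alpha^2$. Together with \eqref{bessel}, \eqref{modes} and Parseval's identity this gives the first claim.

Pulling back by $\Phi_\tau$, $0\le\tau\le1$, preserves the $L^2$-norm and turns the form of $\Phi_\tau\omega$ into
\begin{equation}\label{pull}
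\Ecal_\tau(\phi,\psi)=\int A_\tau\nabla\phi\cdot\nabla\psi+(V_\tau-\lambda)\phi\psi,
\end{equation}
where $A_\tau=(\nabla\Phi_\tau^T\nabla\Phi_\tau)^{-1}$ and $V_\tau(x)=\sum_{z\in\omega}W(\Phi_\tau x-\Phi_\tau z)$. The flow changes the distance between two nearby points at a rate bounded by the strain. As $W$ is radial and Lipschitz,
\begin{equation}\label{pullbounds}
A_\tau={\rm Id}-2\tau S+\Op(D^{-2}),\qquad V_\tau-V\prec(M+|y|)D^{-2}\,\one\{\dist(\cdot,\omega)\le2\}.
\end{equation}
Within distance $2$ of $\omega$ we have $u\le\ell$ and $y\le M'$. So $\Ecal_1(u)=-Y+\Op(1+M^2/s)$, and the second claim follows from \eqref{test}.
\end{proof}

For a complex number $q$ with $|q|=1-s/\alpha$, the function
\begin{equation}\label{pointf}
f(\zeta)=\sum_{k\ge2}(\bar q\zeta)^k/\gamma_k
\end{equation}
is admissible at scale $s$ with $\Theta=\{q/|q|\}$. Indeed, by the expansion of $1/\gamma_k$ it is a finite combination of polylogarithms of $\bar q\zeta$ plus a function with four bounded derivatives. For this $f$, \eqref{bessel} and \eqref{modes} give
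\begin{equation}\label{pointY}
Y_*=-2\pi\beta\,w(a+qR')+O(Ms/\alpha).
\end{equation}

\subsection{The global bound}

\begin{prop}\label{prop-global}
Outside an exceptional event, $\|w\|_\infty\prec1$.
\end{prop}

\begin{proof}
Let $M\in[\ell^{10K},\alpha^{1-\eps}]$ be of the form $2^{-i}\alpha^{1-\eps}$, and let $s=M\ell^K$. By Lemma~\ref{lem-start} it suffices to show that $\|w\|_\infty\le M$ implies $\|w\|_\infty\le M/2$, outside an exceptional event.

Consider the bending fields of $\pm f$, with $f$ as in \eqref{pointf}, for all integer $(a_0,R_0)$ and all $q$ in a $1/\alpha$-net of the circle $|q|=1-s/\alpha$. There are polynomially many of them. By \eqref{transport}, we may assume that none of their flows lowers $t\lambda$ by $\ell$ or more. Choose $(a_0,R_0)$ closest to $(a,R)$. Lemma~\ref{lem-first} gives $Y\prec1+M^2/s$. By \eqref{pointY},
\[
|w(a+qR')|\le M/\ell\qquad\text{for all $q$ with }|q|=1-s/\alpha,
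\]
if $K$ is large. By \eqref{maxpr}, $|w|\le CM/\ell$ at all depths $y\ge3s/2$.

At a point of $\partial B(a,R)$ choose Cartesian coordinates whose second axis points to $a$. On $B(0,20L)$, with $L=M\ell^{2K}$, the function $u_0$ differs from the flat profile by $O(L^2/\alpha)=o(M)$. So Lemma~\ref{lem-flat} applies and gives $|w|\le M/2$ for $|y|\le2s$. For $y<-2s$ use \eqref{wbounds}.
\end{proof}

Let $\Gcal$ be the event on which the conclusions of Lemmas~\ref{lem-reg} and~\ref{lem-start} and of Proposition~\ref{prop-global} hold in the global setting. Then $\bP(\Gcal^{\rm c})\le e^{-c(\log t)^2}$. On $\Gcal$ there is no point of $\omega$ in $B(a,R-(\log t)^C)$, and every disc of radius $(\log t)^C$ that is disjoint from $B(a,R)$ contains one.

\subsection{The local bound}\label{sec-local}
The error in Proposition~\ref{prop-global} exceeds $\sqrt{\log t}$. To locate the traps more precisely we repeat the argument in the local setting, where curvature is negligible. In this subsection $\ell=(\log\log t)^4$.

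\begin{prop}\label{prop-local}
Let $\theta=\theta(t)$ be deterministic. With $\bP$-probability tending to one there is $\hat\rho$ with $|\hat\rho-R|\le(\log t)^C$ such that, on the disc $B(a+\hat\rho e^{i\theta},\sqrt r)$, the conclusions of Lemma~\ref{lem-reg} hold in the local setting and
\[
\big|u(x)-\beta\big(\hat\rho-(x-a)\cdot e^{i\theta}\big)_+\big|\le(\log\log t)^C .
\]
\end{prop}

\begin{proof}
{\it Step 1: the random location.} For each lattice point $z_0$ let $E_{z_0}$ be an exceptional event for $\Rcal=B(z_0,r)$. We claim that, with probability tending to one, $E_{z_0}$ does not occur for the lattice point closest to $z=a+Re^{i\theta}$.

Let $\Wcal_{z_0}$ be the event that there is $\rho\in[\alpha/2,2\alpha]$ with the following two properties, where $a_0=z_0-\rho e^{i\theta}$. The disc $B(a_0,\rho-2r)$ contains no point of $\omega$, and every disc of radius $r$ disjoint from $B(a_0,\rho+2r)$ contains one. This event depends only on $\omega\setminus B(z_0,r)$. On $\Gcal$ it holds if $|z_0-z|\le1$, and it forces $|z_0-z|\le Cr$. Hence $\sum_{z_0}\bP(\Wcal_{z_0})\le Cr^2$, and $\sum_{z_0}\bP(E_{z_0}\cap\Wcal_{z_0})\le Cr^2e^{-c\ell}\to0$. This proves the claim. So we may use the local setting around $z$.

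{\it Step 2: the iteration.} Use Cartesian coordinates $(x_1,y)$ with origin $z$ and with the $y$-axis in direction $-e^{i\theta}$. On $\Gcal$,
\begin{equation}\label{hyp}
|u-\beta y_+|\le M\quad\text{on }B(0,\rho)
\end{equation}
holds with $M=(\log t)^C$ and $\rho=r/4$. We show that if \eqref{hyp} holds with $\ell^{10K}\le M\le(\log t)^C$ and $\sqrt r\le\rho\le r/4$, then it holds with $M/2$ and $\rho\ell^{-K}/2$, after a shift of the origin along the $y$-axis by at most $M/\beta$. This proves the proposition, because $O(\log\log t)$ steps reduce $M$ below $\ell^{10K}$, and they shrink $\rho$ by a factor $r^{o(1)}$ only.

Put $s=M\ell^K$, $M'=M\ell^5$, $\rho'=\rho\ell^{-K}$ and $\tilde w=u-\beta y$. Let $\zeta=x_1+i(y-M')$, shifted by at most $1$ so that $\zeta=0$ is a lattice point. Step~3 will show that
\begin{equation}\label{osc}
|\tilde w(\zeta_0)-\tilde w(\zeta_1)|\le M/10\qquad\text{whenever }|\zeta_0|,|\zeta_1|\le\rho'\text{ and }\im\zeta_0,\im\zeta_1\ge s .
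\end{equation}
Shift the origin so that $\tilde w$ vanishes at one such point. Then Lemma~\ref{lem-flat} applies at every point of the new horizontal axis in $B(0,\rho'/2)$. Together with \eqref{osc} and Lemma~\ref{lem-reg}(iv) it gives the improved version of \eqref{hyp}.

{\it Step 3: proof of \eqref{osc}.} By the interior gradient estimate we may take $\zeta_0,\zeta_1$ from a grid of mesh one. Let
\[
f(\zeta)=\log\frac{\zeta-\overline{\zeta_0}}{\zeta-\overline{\zeta_1}},
\]
and let $F$ be its primitive with $F(0)=0$. Let $\chi=\chi_1(\re\zeta/\rho)\chi_1(\im\zeta/\rho)$, where $\chi_1$ is smooth, equals $1$ on $[-\frac18,\frac18]$ and vanishes outside $[-\frac14,\frac14]$. In the upper half-plane $\mathbb H$ put
\[
\Psi=\chi\,\re\big(F-i\,(\im\zeta)f\big).
\]
Extend $\Psi$ by reflection as before, and let $b=(b_1,b_2)=(-\partial_2\Psi,\partial_1\Psi)$. Where $\chi=1$ in $\mathbb H$, the strain has modulus $C\,\im\zeta\,|f''|$. Where $\chi$ varies, $\nabla^i\Psi\prec\rho'\rho^{-i}$. So with $D=s+\dist(\cdot,\{\re\zeta_0,\re\zeta_1\})$,
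\[
\nabla^ib\prec D^{-i},\qquad S\prec|\im\zeta|D^{-2}+\rho'\rho^{-2}.
\]
The flows of $\pm b$ are the identity outside $\Rcal$, and there are $r^C$ of them. The estimates in the proof of Lemma~\ref{lem-first} apply, with an additional error $\Op(M\rho'/\rho)$ from the last term of $S$. So, outside an exceptional event, $Y\prec1+M\ell^{-K}$. Up to an error of the same size,
\[
Y=2\beta^2\int_{\mathbb H}\partial_2b_2+4\beta\int_{\mathbb H}S{\rm e}_2\cdot\nabla\tilde w .
\]
The first integral equals $-\int_\R\partial_1\Psi=0$. In $\mathbb H$ the Laplacian $\Delta\tilde w=-\lambda u=O(r/\alpha^2)$ is negligible, and $b_1=0$ on the real axis. Integration by parts therefore turns the second term into $-2\beta\int_\R b_2\,\partial_2\tilde w+o(1)$.

On the real axis, $b_2$ coincides with
\[
G=\frac\chi2\Big(\log\Big|\frac{\zeta-\zeta_0}{\zeta-\zeta_1}\Big|+\re f\Big)+\partial_1\chi\,\re F(\re\zeta).
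\]
We have $\partial_2G=0$ on the axis, and $\Delta G=\pi(\delta_{\zeta_0}-\delta_{\zeta_1})+\Op(\rho'\rho^{-3})$ in $\mathbb H$. Green's formula gives
\[
\int_\R b_2\,\partial_2\tilde w=\pi\big(\tilde w(\zeta_0)-\tilde w(\zeta_1)\big)+\Op(1+M\rho'/\rho).
\]
Thus $\tilde w(\zeta_0)-\tilde w(\zeta_1)\prec1+M\ell^{-K}$, which implies \eqref{osc} for large $K$.
\end{proof}

\section{The central limit theorem in the tilted ensemble}\label{sec-clt}

We return to the global setting.

\begin{prop}\label{prop-clt}
For every value of the exponent hidden in \eqref{adm} there are $C_1,C_2$ such that the following holds, with $w_k$ defined by \eqref{modes} for $M=\ell^{C_1}$. Let $f$ be deterministic, depending on $t$, and admissible at a scale $s\ge\ell^{C_2}$. Suppose that
\[
\sigma_t^2=2\pi\nu\sum_{k\ge2}\gamma_k|f_k|^2\longrightarrow\sigma^2<\infty .
\]
Then $Y_*$ converges in distribution under $\bP$ to a centred normal variable with variance $\sigma^2$, and $\limsup_{t\uparrow\infty}\bE[e^{\pm Y_*};\Gcal]\le e^{\sigma^2/2}$.
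\end{prop}

In this section $M$ is absorbed in the notation $\prec$, and $C_2$ is chosen last. By Lemma~\ref{lem-first}, $Y=Y_*+o(1)$ on $\Gcal$ if $|a-a_0|+|R-R_0|\le M$. The next lemma computes the effect of the flow to the same precision. Its proof is deferred to Section~\ref{sec-resp}.

\begin{lemma}[Response to bending]\label{lem-resp}
Uniformly for $\omega\in\Gcal$ with $|a-a_0|+|R-R_0|\le M$,
\[
Y(\Phi_1\omega)=Y(\omega)-\sigma_t^2+o(1),\qquad t\lambda(\Phi_1\omega)-t\lambda(\omega)=-Y(\omega)+\tfrac12\sigma_t^2+o(1).
\]
\end{lemma}

\subsection{Proof of Proposition~\ref{prop-clt} subject to Lemma~\ref{lem-resp}}
Formula \eqref{transport} requires a deterministic flow, so we average over the circle to which the field is adapted. Put $m=M/10$ and $m^+=m+\sqrt m$. For $(a_0,R_0)\in\T\times[\alpha/2,2\alpha]$ let
\[
\Wcal_m=\big\{\omega\cap B(a_0,R_0-m)=\emptyset,\ |R-R_0|\le m\big\}.
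\]
Take $C_1$ large. For $\omega\in\Gcal$, the first condition reads $|a-a_0|\le R-R_0+m+o(m)$. So the set of $(a_0,R_0)$ for which $\omega\in\Wcal_m$ has volume $(1+o(1))\frac{8\pi}3m^3$, and the same is true for $\Wcal_{m^+}$. On $\Gcal\cap\Wcal_{m^+}$ we have $|a-a_0|+|R-R_0|\le M$. If $\omega\in\Gcal\cap\Wcal_m$, then $\Phi_1\omega\in\Wcal_{m^+}$, because $|b|\le\sqrt m$ and, by Lemma~\ref{lem-resp}, $R$ changes by $o(1)$.

Let $g\ge0$ be bounded and uniformly continuous. Apply \eqref{transport} to $G=g(Y)\one_{\Wcal_{m^+}}$ and restrict the left side to $\Gcal\cap\Wcal_m$. By Lemma~\ref{lem-resp},
\[
\bE\Big[g\big(Y_*-\sigma_t^2+o(1)\big)\,e^{Y_*-\sigma_t^2/2+o(1)};\,\Gcal\cap\Wcal_m\Big]\le\bE\big[g(Y);\Wcal_{m^+}\big].
\]
Integrate over $(a_0,R_0)$ and divide by $\frac{8\pi}3m^3$. The variable $Y_*$ does not depend on $(a_0,R_0)$, and the contribution of $\Gcal^{\rm c}$ to the right side is negligible. The choice $g=1$, for $\pm f$, gives the exponential moment bound. In particular $Y_*$ is tight.

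Let $\mu$ be a subsequential limit law of $Y_*$. Applying the above to $\tau f$ gives
\[
\int g(x-\tau\sigma^2)\,e^{\tau x-\tau^2\sigma^2/2}\,\mu(dx)\le\int g\,d\mu\qquad\text{for all }\tau\in\R .
\]
If $\sigma=0$, this forces $\mu=\delta_0$. If $\sigma>0$, it says that the measure $e^{x^2/(2\sigma^2)}\mu(dx)$ dominates each of its translates. This measure is then translation invariant, and hence a multiple of Lebesgue measure. \qed

\subsection{Proof of Lemma~\ref{lem-resp}}\label{sec-resp}
{\it Step 1: the spectral gap.} Let $\|\phi\|_*^2=\int|\nabla\phi|^2+V\phi^2$. On $\Gcal$, integrating \eqref{hardy} and using the trace inequality gives
\begin{equation}\label{outer}
\int_{\{y\le2M'\}}\phi^2+\int_{\partial B(a,R)}\phi^2\prec\|\phi\|_*^2 .
\end{equation}
Multiply $\phi$ by a cut-off function that equals $1$ on $B(a,R)$ and vanishes outside $B(a,R+\sqrt\alpha)$. By \eqref{outer}, this lowers $\|\phi\|_2^2$ by $\Op(\|\phi\|_*^2)$, and the Dirichlet integral of the product is at most $(1+o(1))\|\phi\|_*^2$. By the min--max principle, the second eigenvalue of $-\Delta+V$ is at least $1-o(1)$ times the second Dirichlet eigenvalue of $B(a,R)$. So it is at least $(1+c)\lambda$, and
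\begin{equation}\label{gap}
\Ecal(\phi)\ge c\|\phi\|_*^2\qquad\text{for }\phi\perp u .
\end{equation}
By \eqref{pullbounds} and \eqref{outer}, $\Ecal_\tau(\phi)-\Ecal(\phi)\prec\|\phi\|_*^2/s$. Hence \eqref{gap} also holds for $\Ecal_\tau$ and $\phi\perp\tilde u$. Here $\tilde u=u_\tau\circ\Phi_\tau$, and $u_\tau$ is the eigenfunction of $\Phi_\tau\omega$.

{\it Step 2: an approximate eigenfunction.} Let $B=B(a,R)$, and let $b'$ and $S'$ be the bending field of $\partial B$ and its strain. Let $p$ be the solution of $\Delta p+\lambda p=0$ in $B$ that has boundary values $\beta\re f$ and mean zero on concentric circles. By \eqref{maxpr} and local Schauder estimates, $\nabla^ip\prec D^{-i}$ for $i\le2$. Put
\[
\dot u=(p+b'\cdot\nabla u_0)\one_B,\qquad\hat u=u+\tau\dot u .
\]
The function $\dot u$ vanishes on $\partial B$. In $B$ it satisfies $\nabla^i\dot u\prec D^{-i}$ and, since $b'$ is divergence-free, $(\Delta+\lambda)\dot u=2\operatorname{div}(S'\nabla u_0)$. Integrating by parts and using $\Ecal(u,\cdot)=0$,
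\begin{align*}
\Ecal_\tau(\hat u,\phi)=\int&\big[(A_\tau-{\rm Id})\nabla\hat u+2\tau S'\nabla u_0\one_B\big]\cdot\nabla\phi\\
&+\int\big[(V_\tau-V)\hat u+\tau V\dot u\big]\phi+\tau\int_{\partial B}\partial_n\dot u\;\phi .
\end{align*}
The leading terms in the first bracket cancel. By \eqref{wbounds}, \eqref{bbounds} and \eqref{pullbounds}, what remains is $\Op(D^{-2})$. The second bracket is $\Op(D^{-1})$ in the strip and negligible elsewhere, and $\partial_n\dot u\prec D^{-1}$. With \eqref{outer} we obtain
\[
\Ecal_\tau(\hat u,\phi)\prec s^{-1/2}\|\phi\|_* .
\]
Write $\hat u=c_\tau\tilde u+e$ with $e\perp\tilde u$. Then $\Ecal_\tau(e)=\Ecal_\tau(\hat u,e)$, so Step~1 gives $\|e\|_*\prec s^{-1/2}$. Since $\|\dot u\|_2\prec\alpha$, we also have $c_\tau^2=1+\Op(1/\alpha)$.

{\it Step 3: the change of $Y$.} Put $u^*=\hat u\circ\Phi_\tau^{-1}$. As $\|S\nabla u^*\|_2\prec1$, Step~2 shows that
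\[
Y(\Phi_\tau\omega)=2\int S\nabla u^*\cdot\nabla u^*+o(1).
\]
The region $y\le2M'$ contributes $\Op(1/s)$, both here and in $Y(\omega)$. For $y\ge2M'$ we have
\[
u^*=u+\tau p+e',\qquad\text{with }\nabla e'\prec y^{-2}.
\]
To see this, expand $u_0\circ\Phi_\tau^{-1}$ to first order. The term $-\tau b\cdot\nabla u_0$ cancels the term $\tau b'\cdot\nabla u_0$ of $\tau\dot u$, up to a function with gradient $\Op(D^{-2})$. The same bound holds for the Taylor remainder and for $\dot u\circ\Phi_\tau^{-1}-\dot u$. By \eqref{wbounds}, $w\circ\Phi_\tau^{-1}-w$ has gradient $\Op(y^{-2})$. Finally, $y\le CD$.

Since $S\prec yD^{-2}$ for $y\ge2M'$, all terms involving $e'$ contribute $\Op(1/s)$. So do the terms $S\nabla w\cdot\nabla p$ and $S\nabla p\cdot\nabla p$, and so does replacing $S$ by $S'$ in the remaining term. By \eqref{green} and \eqref{robin} on $B$,
\[
Y(\Phi_\tau\omega)-Y(\omega)=4\tau\int_BS'\nabla u_0\cdot\nabla p+o(1)=-2\pi\beta^2\tau\sum_k\gamma_k|f_k|^2+o(1)=-\tau\sigma_t^2+o(1),
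\]
uniformly in $\tau\in[0,1]$.

{\it Step 4: the change of $\lambda$.} First-order perturbation theory gives
\[
\frac d{d\tau}\,t\lambda(\Phi_\tau\omega)=-Y(\Phi_\tau\omega)+\int\partial_\tau V_\tau\,\tilde u^2 .
\]
The derivative $\partial_\tau V_\tau$ obeys the bound for $V_\tau-V$ in \eqref{pullbounds}. Inserting $c_\tau\tilde u=\hat u-e$ and using \eqref{outer}, the last integral is $\Op(1/s)$. Integration over $\tau\in[0,1]$ completes the proof. \qed

\section{The annealed measure: Proofs of Theorems~\ref{thm-field} and~\ref{thm-point}}\label{sec-proofs}

\subsection{Reduction to the tilted ensemble}\label{sec-red}
Brownian motion leaves $[-N/4,N/4]^2$ before time $t$ with probability at most $e^{-ct^3}$, whereas $\langle U(t)\rangle\ge e^{-C\alpha^2}$. So we may restrict $\omega$ to the centred square of side $N$ and work on $\T$. This changes $\Q_t$ by $o(1)$ in total variation and $v(t,\cdot)$ by at most $e^{-ct^3}$.

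Our statements are translation invariant, so we may also shift $(\omega,X)$ by a uniform random vector. Let $k_t$ be the heat kernel of $\Delta-V$ on $\T$. After the shift, $(\omega,X_0,X_t)$ has a density proportional to $k_t(X_0,X_t)$. We always have $\iint k_t\le N^2e^{-t\lambda}$. On $\Gcal$, the gap \eqref{gap} gives
\begin{equation}\label{kernel}
k_t(x,x')=e^{-t\lambda}\big(u(x)u(x')/t+O(e^{-c\alpha^2})\big).
\end{equation}
Moreover, $(\int u)^2/t=(c+o(1))\alpha^2$ on $\Gcal$, with a deterministic constant $c>0$. We draw three conclusions.
\begin{itemize}
\item[(a)] The law of $\omega$ under $\Q_t$ is within $o(1)$ of $\bP$ in total variation.
\item[(b)] Given $\omega\in\Gcal$, both $X_0$ and $X_t$ have approximately the density $u/\int u$. So $u(X_0),u(X_t)\ge\delta\alpha$, except with a probability that is small if $\delta$ is small. On this event $v(t,\cdot)$ is a multiple of $u+O(e^{-c\alpha^2})$. The maximum of $u$ is nondegenerate by \eqref{wbounds}, so $|a_t-a|\le e^{-c\alpha^2}$.
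\item[(c)] Let $P^*$ be the law of the stationary diffusion with generator $\Delta+2\nabla\log u\cdot\nabla$ on $[0,t]$. Given $\omega\in\Gcal$, the law of $X$ has a density with respect to $P^*$ that is at most $C\alpha^2/(u(X_0)u(X_t))$. By (b), events whose $P^*$-probability tends to zero are also negligible under $\Q_t$.
\end{itemize}

\subsection{Proof of Theorem~\ref{thm-field}}
Let $\rho_*$ be the radius at which $u_0$ equals $\eps_tu(a)$. Its depth $y_*=R-\rho_*$ is of order $\eps_t\alpha$. On $\Gcal$ we have $w\prec1$, and at depths $y\asymp y_*$ we have $\nabla w\prec1/y_*$ and $|\nabla u_0|=\beta(1+O(y_*/\alpha))$. Together with (b) this gives, uniformly in $\theta$,
\[
\rho_t(\theta)=\rho_*+\beta^{-1}w(a+\rho_*e^{i\theta})+\Op(1/y_*+y_*/\alpha).
\]
The error is $o(1)$ if the constant $C$ in the theorem is large. As $w$ has mean zero on circles around $a$, it remains to treat the function $\beta^{-1}w(a+\rho_*e^{i\theta})$ under $\bP$.

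For fixed $k$, its $k$th mode is $(1+o(1))w_k/\beta$, by \eqref{bessel} and \eqref{modes}. Apply Proposition~\ref{prop-clt} to fixed polynomials $f$, with $s=\alpha$. It shows that the real and imaginary parts of the variables $w_k/\beta$, $k\ge2$, converge jointly to independent centred normal variables with variances $1/(2\pi\nu\gamma_k)$. These are the modes of \eqref{field}.

For tightness, fix $\eta>0$ and let $k_0=\ell^{C/\eta}$ with $C$ large. By Parseval's identity and $w\prec1$, the modes $k>k_0$ contribute $o(1)$ to the $H^{-\eta}$-norm. For $k\le k_0$, the functions $k^{-1/2}\zeta^k$ and $ik^{-1/2}\zeta^k$ are admissible at scale $\alpha$, with a common exponent. The exponential moment bound in Proposition~\ref{prop-clt} holds along every sequence of such functions, so $\bE[|w_k|^2;\Gcal]\le C/k$ uniformly for $k\le k_0$. In this range the $k$th mode on the circle of radius $\rho_*$ is at most $C|w_k|$. Since $\sum_kk^{-1-2\eta}<\infty$, the proof is complete. \qed

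\subsection{Proof of Theorem~\ref{thm-point}}
We take $R_t=R$. Let $s$ be a large power of $\log t$, and put $q_l=(1-s/\alpha)e^{i\theta_l}$. For real numbers $c_1,\dots,c_n$ apply Proposition~\ref{prop-clt} to
\[
f(\zeta)=\frac1{\sqrt{\log\alpha}}\sum_{l=1}^nc_l\sum_{k\ge2}\frac{(\overline{q_l}\,\zeta)^k}{\gamma_k}.
\]
Since $\re\sum_{k\ge2}\zeta^k/\gamma_k=-\log|1-\zeta|+O(1)$, we have $\sigma_t^2\to2\pi\nu\sum_{k,l}c_kc_l\kappa_{kl}$. By \eqref{pointY} and $\log\alpha\sim\frac14\log t$, the vector
\begin{equation}\label{vector}
\sqrt{\frac{8\pi\nu}{\log t}}\;\big(\beta^{-1}w(a+q_lR')\big)_{l=1,\dots,n}
\end{equation}
converges to the Gaussian vector in the theorem.

Now fix $\theta=\theta_l$, and let $\hat\rho$ be as in Proposition~\ref{prop-local}. Let $L$ be a large power of $\log\log t$. The point $a+q_lR'$ lies in the disc of that proposition, where $u_0$ is flat up to $O(r/\alpha)$. Hence
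\[
\big|\beta^{-1}w(a+q_lR')-(\hat\rho-R)\big|\le L .
\]
In view of \eqref{vector} and (a), it suffices to show that $\rho_t^{\rm trap}(\theta)$ and $\rho_t^{\rm path}(\theta)$ lie within $L^2+1$ of $\hat\rho$. Write $x_\rho=a+\rho e^{i\theta}$. We use Lemma~\ref{lem-reg} in the local setting for $|\rho-\hat\rho|\le\sqrt r/2$, and in the global setting otherwise.

{\it The traps.} For $\rho\le\hat\rho-L$, Lemma~\ref{lem-reg}(i) shows that no point of $\omega$ is within distance $3$ of $x_\rho$. For $\hat\rho+L\le\rho\le N/2$, Lemma~\ref{lem-reg}(iv) shows that $u$ is very small within distance $4$ of $x_\rho$. It is at most $e^{-(\log\log t)^4}$ there, and at most $e^{-(\log t)^2}$ if $\rho\ge\hat\rho+\sqrt r/2$. By Lemma~\ref{lem-reg}(v), applied to the ray from $a_t$, we get $|\rho_t^{\rm trap}(\theta)-\hat\rho|\le2L$.

{\it The path.} By (c) we may work under $P^*$. For a closed set $\Dcal$, let $H_\Dcal$ be the operator $-\Delta+V-\lambda$ with zero boundary condition on $\Dcal$. Then
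\[
P^*(X\text{ avoids }\Dcal)=t^{-1}\int u\,e^{-tH_\Dcal}u .
\]

First let $\Dcal$ be the set of points within distance $2$ of $\{x_\rho\colon\hat\rho+L\le\rho\le N/2\}$. Let $\chi$ vanish on $\Dcal$ and equal $1$ at distance $1$ or more from $\Dcal$. The bounds on $u$ just obtained give $\Ecal(\chi u)=o(1)$ and $\|\chi u\|_2^2=t-o(1)$. By positivity of the semigroup and Jensen's inequality for the spectral measure,
\[
P^*(X\text{ avoids }\Dcal)\ge t^{-1}\|\chi u\|_2^2\,\exp\big\{-t\,\Ecal(\chi u)/\|\chi u\|_2^2\big\}\longrightarrow1 .
\]
So $\rho_t^{\rm path}(\theta)\le\hat\rho+L+1$.

Next let $\Dcal$ be the closed disc of radius $1/2$ around $x_\rho$, where $\rho=\hat\rho-L^2$. On $\Dcal$ we have $u\ge cL^2$, and there is a point of $\omega$ within distance $2L^2$. Let $\phi$ vanish on $\Dcal$ and satisfy $\|\phi\|_2^2=t$. Write $\phi=c'u+e$ with $e\perp u$. If $|c'|\ge1/2$, then \eqref{hardy} gives $\|e\|_*^2\ge cL^4/(\log L)^2$. If $|c'|<1/2$, then $\|e\|_*^2\ge\lambda\|e\|_2^2\ge c\alpha^2$. In both cases \eqref{gap} gives $\Ecal(\phi)=\Ecal(e)\ge L$. So the bottom of the spectrum of $tH_\Dcal$ is at least $L$, and $P^*(X\text{ avoids }\Dcal)\le e^{-L}$. Hence $\rho_t^{\rm path}(\theta)\ge\hat\rho-L^2$ with probability tending to one. \qed

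\renewcommand{\refname}{Bibliography}
\begin{thebibliography}{DFSX20}
\bibitem[AC81]{AC81} H.W.~Alt and L.A.~Caffarelli. Existence and regularity for a minimum problem with free boundary. {\it J. Reine Angew. Math.} {\bf 325} (1981).
\bibitem[BC18]{BC18} N.~Berestycki and R.~Cerf. The random walk penalised by its range in dimensions $d\ge3$. arXiv:1811.04700.
\bibitem[BKS18]{BKS18} M.~Biskup, W.~K\"onig and R.S.~dos Santos. Mass concentration and aging in the parabolic Anderson model with doubly-exponential tails. {\it Probab. Theory Relat. Fields} {\bf 171} (2018).
\bibitem[B94]{B94} E.~Bolthausen. Localization of a two-dimensional random walk with an attractive path interaction. {\it Ann. Probab.} {\bf 22} (1994).
\bibitem[BDV15]{BDV15} L.~Brasco, G.~De Philippis and B.~Velichkov. Faber--Krahn inequalities in sharp quantitative form. {\it Duke Math. J.} {\bf 164} (2015).
\bibitem[DS20]{DS20} D.~De Silva and O.~Savin. Almost minimizers of the one-phase free boundary problem. {\it Comm. Partial Differential Equations} {\bf 45} (2020).
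\bibitem[DFSX20]{DFSX20} J.~Ding, R.~Fukushima, R.~Sun and C.~Xu. Geometry of the random walk range conditioned on survival among Bernoulli obstacles. {\it Probab. Theory Relat. Fields} {\bf 177} (2020). arXiv:1806.08319.
\bibitem[DX20]{DX20} J.~Ding and C.~Xu. Localization for random walks among random obstacles in a single Euclidean ball. {\it Comm. Math. Phys.} {\bf 375} (2020). arXiv:1807.08168.
\bibitem[DV75]{DV75} M.D.~Donsker and S.R.S.~Varadhan. Asymptotics for the Wiener sausage. {\it Comm. Pure Appl. Math.} {\bf 28} (1975).
\bibitem[GKM07]{GKM07} J.~G\"artner, W.~K\"onig and S.~Molchanov. Geometric characterization of intermittency in the parabolic Anderson model. {\it Ann. Probab.} {\bf 35} (2007).
\bibitem[GK09]{GK09} G.~Gr\"uninger and W.~K\"onig. Potential confinement property of the parabolic Anderson model. {\it Ann. Inst. H. Poincar\'e Probab. Statist.} {\bf 45} (2009).
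\bibitem[HKM06]{HKM06} R.~van der Hofstad, W.~K\"onig and P.~M\"orters. The universality classes in the parabolic Anderson model. {\it Comm. Math. Phys.} {\bf 267} (2006).
\bibitem[J98]{J98} K.~Johansson. On fluctuations of eigenvalues of random Hermitian matrices. {\it Duke Math. J.} {\bf 91} (1998).
\bibitem[LS18]{LS18} T.~Lebl\'e and S.~Serfaty. Fluctuations of two dimensional Coulomb gases. {\it Geom. Funct. Anal.} {\bf 28} (2018).
\bibitem[PS51]{PS51} G.~P\'olya and G.~Szeg\H{o}. {\it Isoperimetric Inequalities in Mathematical Physics.} Princeton University Press (1951).
\bibitem[P99]{P99} T.~Povel. Confinement of Brownian motion among Poissonian obstacles in $\R^d$, $d\ge3$. {\it Probab. Theory Relat. Fields} {\bf 114} (1999).
\bibitem[S91]{S91} A.-S.~Sznitman. On the confinement property of two-dimensional Brownian motion among Poissonian obstacles. {\it Comm. Pure Appl. Math.} {\bf 44} (1991).
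\bibitem[S98]{S98} A.-S.~Sznitman. {\it Brownian Motion, Obstacles and Random Media.} Springer (1998).
\end{thebibliography}

\end{document}
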